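\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbf{k}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rlQ}{\mathsf{Q}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\chr}{char}

\begin{document}

\title[Representation type of cyclotomic quiver Hecke algebras]
{Representation type of cyclotomic quiver Hecke algebras of arbitrary symmetrizable type}
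\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine whether the cyclotomic quiver Hecke algebra $R^\Lambda(\beta)$ is of finite, tame or wild representation type. The Cartan matrix is any symmetrizable one, and there is no restriction on $\Lambda$, $\beta$, the parameters or the characteristic. Up to the action of the Weyl group, the algebras which are neither semisimple nor wild fall into ten families. On the way we prove that $R^\Lambda(\beta)$ is indecomposable.
\end{abstract}

\maketitle

\section*{Introduction}

The cyclotomic quiver Hecke algebra $R^\Lambda(\beta)$ of Khovanov--Lauda \cite{KL} and Rouquier \cite{Ro} categorifies the weight space $V(\Lambda)_{\Lambda-\beta}$ of an integrable module over a symmetrizable Kac--Moody algebra. Blocks of the Hecke algebras of the symmetric groups arise from the basic module in type $A^{(1)}_\ell$ at one parameter value, and Erdmann and Nakano \cite{EN} found their representation type. Ariki, Iijima and Park \cite{AIP} extended this to all parameter values.

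Further progress has been made one Lie type at a time. Ariki and Park treated $\Lambda_0$ in types $A^{(2)}_{2\ell}$, $D^{(2)}_{\ell+1}$ and $C^{(1)}_\ell$ \cite{AP1,AP2,AP3}, and Chung and Hudak \cite{CH} completed level one in type $C^{(1)}_\ell$. In type $A^{(1)}_\ell$, level two is due to Ariki \cite{Ar} and the higher levels to Ariki, Song and Wang \cite{ASW}. Ariki, Hudak, Song and Wang \cite{AHSW} settled the higher levels in type $C^{(1)}_\ell$. The criteria in these two types are reformulated by means of abaci in \cite{HHLQ}. As far as we know, no other affine type and no indefinite type has been treated at all levels.

In this paper we solve the problem for every symmetrizable Cartan matrix (Theorem \ref{main}). One may assume that $\mu=\Lambda-\beta$ is dominant and $\beta\ne0$. Then $R^\Lambda(\beta)$ is wild unless $\mu$ is reached from a higher weight $\la$ along a subdiagram in one of the ten ways listed in Definition \ref{list}. In nine of them the basic algebra at $\la$ is a truncated polynomial ring, which is computed by an explicit recursion. In the remaining one it is a Brauer tree algebra with two edges. As an application we obtain the Erdmann--Nakano type theorem for $R^{\Lambda_0}(k\delta)$ in all affine types (Corollary \ref{levelone}).

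Our second result is that every nonzero $R^\Lambda(\beta)$ is indecomposable (Theorem \ref{block}). This is known as the indecomposability conjecture; see \cite{SVV,HS} for the conjecture and the known cases. We have not found an earlier proof in general.

The use of the Weyl group and of the functors $F_i$ to compare different weights comes from \cite{AP1,ASW}. Those papers work downwards from $\Lambda$. We work upwards from $\mu$ instead, and show that if the algebra is not wild then, outside one family, the basic algebra at every weight above $\mu$ is a truncated polynomial ring. The tools are the Grassmannian algebras of Chuang and Rouquier \cite{CR} and a variant of an argument of Kac on dominant weights.

In \S1 and \S2 we fix notation and prove the indecomposability. The ten families and their representation types are given in \S3. We study a single root string through $\mu$ in \S4 and several strings in \S5. The main theorem follows in \S6. The appendix treats the symmetric algebras with two vertices which occur in the proofs.

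\section{Preliminaries}

\subsection{Cartan datum}
Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, with Kac--Moody algebra $\g$, simple roots $\al_i$, simple coroots $h_i$, simple reflections $r_i$ and invariant form $(\ |\ )$. Put
\[
d_i=(\al_i|\al_i)/2,\qquad c_{ij}=-a_{ij}\ \ (i\ne j),\qquad \la_i=\langle h_i,\la\rangle .
\]
Thus $d_ic_{ij}=d_jc_{ji}$. We identify $J\subseteq I$ with its Dynkin diagram, and write $\g_J$ for the corresponding subalgebra and $\rlQ^+_J=\sum_{j\in J}\mathbb Z_{\ge0}\al_j$. Vertices are numbered as in \cite{Kac}, and fundamental weights are denoted by $\varpi_j$. In type $B_n$ we write $\al_s=\epsilon_s-\epsilon_{s+1}$ and $\al_n=\epsilon_n$.

Fix a dominant integral weight $\Lambda$. Let $\Omega$ be the set of weights of $V=V(\Lambda)$. We call $\la\in\Omega$ \emph{$J$-maximal} if $\la+\al_j\notin\Omega$ for all $j\in J$. The next lemma adapts the proof of \cite[Prop.~11.2]{Kac}.

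\begin{lemma}\label{descent}
Let $\kappa<\la$ be in $\Omega$ and $J=\supp(\la-\kappa)$.
\begin{enumerate}
\item If $\kappa_j\ge0$ for all $j\in J$, then $\la_j\ge1$ for some $j\in J$. Hence $\kappa$ is reached from $\la$ by steps $\rho\mapsto\rho-\al_j$ with $\rho_j\ge1$.
\item We have $\kappa+\al_j\in\Omega$ for some $j\in J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\gamma=\la-\kappa$ and $\beta=\Lambda-\la$, and suppose $\la_j\le0$ on $J$. Then $(\al_l|\gamma)\le0$ for every $l\in I$, so
\[
0\ge(\la|\gamma)=(\Lambda|\gamma)-(\beta|\gamma)\ge0 .
\]
Therefore $\Lambda$ vanishes on $J$, and no vertex of $\supp\beta\setminus J$ is adjacent to $J$. In a monomial of weight $-\beta-\gamma$ in the Chevalley generators, the rightmost generator indexed by $J$ commutes with those to its right and kills the highest weight vector. So $V_\kappa=0$, a contradiction.

(2) This is clear if $\kappa_j<0$ for some $j\in J$, and follows from (1) otherwise.
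\end{proof}

\subsection{Finite dimensional algebras}
The field $\bR$ is algebraically closed, and tame means tame and not of finite type. For a local algebra $B$, put $\emb B=\dim\Rad B/\Rad^2B$. We call $B$ \emph{uniserial} if $\emb B\le1$, that is, if $B\simeq\bR[z]/(z^k)$ with $k\ge1$. The \emph{Brauer line} $(m_0,\dots,m_n)$ is the Brauer graph algebra of the straight line with $n$ edges and these multiplicities. We use the following facts; see \cite{Er} for (R1) and (R2), and \cite{Dr,Rin} for (R3).

\begin{itemize}
\item[(R1)] Being of finite type, and being not wild, pass to quotients and to truncations $eAe$. A symmetric algebra $A$ has the same type as $A/\Soc A$. Special biserial algebras are not wild. A Brauer line is of finite type if and only if at most one multiplicity exceeds $1$.
\item[(R2)] If $A$ is not wild, each component of its separated quiver is Dynkin or Euclidean. If $\Rad^2A=0$, the converse holds, and $A$ is of finite type if and only if all components are Dynkin.
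\item[(R3)] A local algebra with $\emb\ge3$ is wild. Let $\m=(x,y)$. A finite dimensional algebra $\bR[[x,y]]/N$ with $N\subseteq\m^2$ is wild if $N\subseteq(l^2)+\m^3$ for some linear form $l$, and tame otherwise.
\end{itemize}

By (R2), an algebra is wild if two loops and a third arrow start at one vertex, or if a loop and a double arrow do. It is also wild if two vertices carry loops and are joined in both directions, and one of them meets a further arrow.

\section{Quiver Hecke algebras}

\subsection{Quiver Hecke algebras}
For $i\ne j$ choose $Q_{ij}(u,v)=Q_{ji}(v,u)\in\bR[u,v]$ which is homogeneous for $\deg u=2d_i$, $\deg v=2d_j$, and in which $u^{c_{ij}}$ and $v^{c_{ji}}$ have nonzero coefficients. Put $Q_{ii}=0$. For $\beta\in\rlQ_I^+$, the quiver Hecke algebra $R(\beta)$ is generated by orthogonal idempotents $e(\nu)$ with sum $1$, indexed by the words $\nu$ of weight $\beta$, by commuting \emph{dots} $x_a$ which commute with the $e(\nu)$, and by elements $\psi_a$. The relations are $\psi_ae(\nu)=e(s_a\nu)\psi_a$, $\psi_a\psi_b=\psi_b\psi_a$ for $|a-b|>1$, and
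\begin{gather*}
\psi_a^2e(\nu)=Q_{\nu_a\nu_{a+1}}(x_a,x_{a+1})e(\nu),\qquad
(\psi_ax_b-x_{s_a(b)}\psi_a)e(\nu)=\delta_{\nu_a\nu_{a+1}}(\delta_{b,a+1}-\delta_{ba})e(\nu),\\
(\psi_{a+1}\psi_a\psi_{a+1}-\psi_a\psi_{a+1}\psi_a)e(\nu)=\delta_{\nu_a\nu_{a+2}}
\frac{Q_{\nu_a\nu_{a+1}}(x_a,x_{a+1})-Q_{\nu_a\nu_{a+1}}(x_{a+2},x_{a+1})}{x_a-x_{a+2}}e(\nu).
\end{gather*}
It is graded, with $\deg x_ae(\nu)=2d_{\nu_a}$. The algebra $R^\Lambda(\beta)$ is its quotient by the relations $x_1^{\langle h_{\nu_1},\Lambda\rangle}e(\nu)=0$. On a tree in which each edge has $c_{ij}=1$ or $c_{ji}=1$, rescaling the generators normalizes the coefficients of the $Q_{ij}$ \cite{AIP}, and we do so freely.

We write $R_\la=R^\Lambda(\Lambda-\la)$, and $A_\la$ for its graded basic algebra. The following facts are known.

\begin{itemize}
\item[(Q1)] \cite{KK,Ka} Restriction $E_i$ and induction $F_i$ are exact and biadjoint. We have $E_iF_j\simeq F_jE_i$ for $i\ne j$. On $R_\la$-modules with $\la_i\ge0$ we have $E_iF_i\simeq F_iE_i\oplus\mathrm{id}^{\oplus\la_i}$, the last summands being given by the powers of the new dot. The Grothendieck group of projective modules is a lattice in $V$, on which $\dim\Hom$ is the Shapovalov form. In particular $R_\la$ has $\dim V_\la$ irreducible modules, and $F_i$ is faithful if $\la_i\ge1$.
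\item[(Q2)] $R_\la$ is a symmetric algebra \cite{SVV}. Its irreducible modules are self-dual \cite{KL}, so the quiver of any truncation has as many arrows $s\to t$ as $t\to s$.
\item[(Q3)] $R_\la$ and $R_{r_i\la}$ are derived equivalent \cite{CR}. So they have the same number of blocks, and the same representation type by \cite{Ric,Kr}; compare \cite{AP1}.
\item[(Q4)] \cite[Prop.~5.20]{CR} Let $L$ be irreducible. Then $F_iL$ is zero or has an irreducible top. If $E_i^2L=0$, then $E_iL$ is zero or irreducible.
\end{itemize}

\subsection{Reduction to a subdiagram}
Let $\sigma_j\in R_\la$ be the sum of the dots of colour $j$. It is central of degree $2d_j$. Consider the Laurent series in $u^{-1}$
\[
\Phi_j(u)=\sum_\nu u^{\langle h_j,\Lambda\rangle}\prod_{\nu_a\ne j}Q_{j\nu_a}(u,x_a)\prod_{\nu_a=j}(u-x_a)^{-2}\,e(\nu),
\]
rescaled to have leading term $u^{\la_j}$. The coefficient of $u^{\la_j-r}$ is central of degree $2rd_j$. When $F_i$ is applied and $y$ is the new dot, we have, up to a scalar,
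\begin{equation}\label{rec}
\Phi_j\mapsto\Phi_j\,Q_{ji}(u,y)\quad(j\ne i),\qquad \Phi_i\mapsto\Phi_i\,(u-y)^{-2}.
\end{equation}
Suppose $\la+\al_j\notin\Omega$. By \cite[Theorem 5.2 and its proof]{KK}, $\Phi_j$ is then a polynomial, and the truncation of $R_{\la-\al_j}$ to the words ending in $j$ is $R_\la[x]/(\Phi_j(x))$.

\begin{lemma}\label{levi}
Let $\la$ be $J$-maximal, $K=A_\la$ and $\gamma\in\rlQ_J^+$. Then
\[
R(K,\gamma)=K\otimes R(\gamma)\big/\big(\Phi_{\nu_1}(x_1)e(\nu)\big)_\nu
\]
is a truncation of $R_{\la-\gamma}$. The two algebras are Morita equivalent if $V_{\la-\gamma}\subseteq U(\g_J)V_\la$.
\end{lemma}
\begin{proof}
Put $\beta=\Lambda-\la$, and let $e$ be the sum of the $e(\nu\nu')$ with $\nu$ of weight $\beta$ and $\nu'$ of weight $\gamma$. By the Mackey filtration \cite{KL}, $eR(\beta+\gamma)e$ is spanned by $R(\beta)\otimes R(\gamma)$ and by elements which factor through some $e(\nu\nu')$ as above with $\nu$ ending in a letter of $J$. These idempotents vanish in $R_{\la-\gamma}$. So $R_\la\otimes R(\gamma)$ maps onto $eR_{\la-\gamma}e$, and the elements $\Phi_{\nu_1}(x_1)e(\nu)$ go to zero.

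The lower coefficients of $\Phi_j$ lie in $\Rad R_\la$. Filtering by the powers of this radical, we see that the quotient by these elements has dimension at most $\dim R_\la\cdot\dim R^\la(\gamma)$, where $R^\la(\gamma)$ is formed for $\g_J$. By (Q1) this number is $\dim eR_{\la-\gamma}e$, because $V_\la$ consists of highest weight vectors for $\g_J$. This proves the first claim. Under the last hypothesis the summands of $R_{\la-\gamma}e$ span $V_{\la-\gamma}$, so they include all indecomposable projective modules.
\end{proof}

Two special cases will be used constantly. First let $J=\{i\}$, $\gamma=p\al_i$ and $\Phi_i=u^n+t_1u^{n-1}+\dots+t_n$. Then $R(K,\gamma)$ is a cyclotomic nil Hecke algebra over $K$. It is a matrix algebra over the algebra $K\langle p\rangle$ obtained by adjoining the coefficients of a factorization of $\Phi_i$ into monic factors of degrees $p$ and $n-p$; see \cite[\S3]{CR}. Explicitly, $K\langle p\rangle$ is generated over $K$ by central elements $s_1,\dots,s_p$, the elementary symmetric functions of the new dots, with the relations
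\begin{equation}\label{grass}
\eta_r+t_1\eta_{r-1}+\dots+t_r=0\qquad(n-p<r\le n),
\end{equation}
where the $\eta_r$ are the complete symmetric functions. It is free over $K$, and modulo $\Rad K$ it is a product of copies of $H^*(\mathrm{Gr}(p,n))$. Moreover $K\langle1\rangle=K[x]/(\Phi_i)$ and $K\langle p\rangle\simeq K\langle n-p\rangle$.

Next let $J=\{i,j\}$ be an edge, $\la_i,\la_j\ge1$ and $\gamma=\al_i+\al_j$, and let $K$ be commutative and local. We call this a \emph{thin pair}. Name the dots by their colours and put $D=K[x_i,x_j]$ and $Q=Q_{ij}(x_i,x_j)$. The relations give two indecomposable projective modules $P_i,P_j$, where $P_i$ corresponds to the word ending in $i$, with
\begin{equation}\label{thin}
\End P_i=D/(\Phi_iQ,\Phi_j),\quad \End P_j=D/(\Phi_i,\Phi_jQ),\quad \Hom(P_i,P_j)=D/(\Phi_i,\Phi_j)\,\psi_1,
\end{equation}
and $\psi_1^2=Q$.

\begin{defn}
Let $\mu\in\Omega$ be dominant, and let $\la\in\mu+\rlQ_J^+$ be $J$-maximal. We call $\la$ the \emph{$J$-summit} of $\mu$ if $V_\rho\subseteq U(\g_J)V_\la$ for all $\rho\ne\mu$ in $\mu+\rlQ^+_J$. We call $(J,\la)$ a \emph{reduction} of $\mu$ if $V_\mu\subseteq U(\g_J)V_\la$. Equivalently, $\dim V_\mu$ is $\dim V_\la$ times the multiplicity of $\mu$ in the irreducible $\g_J$-module of highest weight $\la$.
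\end{defn}

For a reduction, $R_\mu$ is Morita equivalent to $R(A_\la,\la-\mu)$. Also $\la$ is the $J$-summit, since $V$ is a semisimple $\g_J$-module and, by Lemma \ref{descent}, a product of operators $F_j$ with $j\in J$ embeds $V_\rho$ in $V_\mu$.

\subsection{Uniserial weights}
We call $\rho\in\Omega$ \emph{uniserial} if $A_\rho$ is a uniserial local algebra.

\begin{lemma}\label{local}
Let $K$ be local and $T=K[x]/(\Phi)$, where $\Phi$ is monic of degree $n\ge2$ and its other coefficients are central and lie in $\Rad K$.
\begin{enumerate}
\item We have $\emb T=\emb K+1$ if $\Phi(0)\in\Rad^2K$, and $\emb T=\emb K$ otherwise. If $T$ is not wild, then $K$ is uniserial.
\item Let $K=\bR[z]/(z^k)$ with $k\ge2$, and let $\Phi$ be homogeneous for positive degrees of $x$ and $z$. Then $T$ is uniserial if and only if $\Phi=x^n+az$ with $a\neq0$. Otherwise $T$ is tame if $k=n=2$ or the quadratic part of $\Phi\in\bR[x,z]$ is a product of two independent linear forms, and wild if neither holds. In particular, if $\deg z\le\deg x$, then $T$ is not uniserial, and it is wild for $n\ge3$.
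\end{enumerate}
\end{lemma}
\begin{proof}
The formula for $\emb T$ is clear. If $T$ is not wild and $\emb K\ge2$, then $K$ is generated by the central element $\Phi(0)$ and one more element $v$. Eliminating $\Phi(0)$, we present $T$ as a quotient of $\bR[[x,v]]$ with relations in $(v^2)+\m^3$. This contradicts (R3). Part (2) is (R3) for the ideal $(z^k,\Phi)$.
\end{proof}

\begin{lemma}\label{uni}
\begin{enumerate}
\item If $\rho\pm\al_i\in\Omega$, then $\sigma_i\notin\Rad^2\End P$ for some indecomposable projective $R_\rho$-module $P$. In particular, if $A_\rho=\bR$ and $\rho_j\ge0$ on $J$, then $\rho$ is $J$-maximal.
\item If $\dim V_\rho=1$, then $A_\rho$ is obtained from $\bR$ by a sequence of steps $K\mapsto K\langle p\rangle$. It is commutative and positively graded. There is a graded isomorphism $A_\rho\simeq A_{r_i\rho}$ which preserves $\sigma_l$ for $l\ne i$.
\item If $\mu$ is dominant and every $\mu+\al_i\in\Omega$ is uniserial, then every weight $\rho>\mu$ is uniserial.
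\end{enumerate}
\end{lemma}
\begin{proof}
Let $\la=\rho+p\al_i$ be the top of the $i$-string through $\rho$, and put $K=A_\la$ and $n=\la_i$.

In (1) we have $0<p<n$, and $\sigma_i$ maps to the generator $s_1$ of $H^*(\mathrm{Gr}(p,n))$.

In (2) we have $\dim V_\la=1$, $A_\rho=K\langle p\rangle$ and $A_{r_i\rho}=K\langle n-p\rangle$. If $\rho\ne\Lambda$, we can choose $i$ with $p\ge1$ and use induction.

For (3), by Lemma \ref{descent} it suffices to show that $\rho$ is uniserial if $\rho_i\ge1$ and $\rho-\al_i$ is uniserial. Then $\dim V_\rho=1$, $n\ge2p+1$, and $K\langle p+1\rangle$ is uniserial. If $p=0$, use Lemma \ref{local}(1). Otherwise $H^*(\mathrm{Gr}(p+1,n))$ is uniserial only for $(p,n)=(1,3)$, and then $K\langle1\rangle\simeq K\langle2\rangle$.
\end{proof}

\subsection{Indecomposability}
For a dominant $\mu\in\Omega$, put
\[
S=\{i\in I\mid\mu+\al_i\in\Omega\}.
\]
Distinct $i,j\in S$ are \emph{linked} if $\mu+\al_i+\al_j\in\Omega$.

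\begin{thm}\label{block}
The algebra $R_\mu$ is indecomposable for every $\mu\in\Omega$.
\end{thm}
\begin{proof}
We use induction on the height of $\Lambda-\mu$. By (Q3) we may assume that $\mu$ is dominant and $\mu\ne\Lambda$. Let $i\in S$, and let $L,L'$ be irreducible $R_{\mu+\al_i}$-modules. Then $F_iL$ is indecomposable by (Q4), and $\Ext^1(L,L')$ is a summand of $\Ext^1(F_iL,F_iL')$ by (Q1). So the image of $F_i$ lies in one block $\mathcal B_i$ of $R_\mu$. Every block is of this form.

Let $i,j$ be linked and $\rho=\mu+\al_i+\al_j$. By Lemma \ref{descent} we may assume $\rho_j\ge1$. Choose an $R_\rho$-module $M$ with $F_iM\ne0$. Then
\[
\Hom(F_iF_jM,F_jF_iM)\simeq\Hom(E_jF_jM,E_iF_iM)\supseteq\Hom(M,E_iF_iM)\ne0,
\]
so $\mathcal B_i=\mathcal B_j$.

It remains to show that $S(\la)=S\cap\supp(\la-\mu)$ is connected under linking for every weight $\la>\mu$; the case $\la=\Lambda$ gives the theorem. This is trivial if $\la-\mu$ is a simple root. Otherwise choose $l\in\supp(\la-\mu)$ with $\la_l\ge1$. By induction $S(\la-\al_l)$ is connected. If it differs from $S(\la)$, then $l\in S$ and $\al_l$ occurs exactly once in $\la-\mu$. Lemma \ref{descent}(2) for $\mu+\al_l<\la$ gives $j\in\supp(\la-\al_l-\mu)$ with $\rho=\mu+\al_l+\al_j\in\Omega$. Since $\la-\rho$ does not involve $\al_l$, we have $\rho_l\ge\la_l\ge1$. Hence $\mu+\al_j\in\Omega$, and $l$ is linked to $j\in S(\la-\al_l)$.
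\end{proof}

\section{Quiver Hecke algebras of finite and tame type}

\subsection{The ten families}

\begin{defn}\label{list}
Let $\mu\in\Omega$ be dominant and let $(J,\la)$ be a reduction of $\mu$. Put $\gamma=\la-\mu$ and $K=A_\la$, and take the polynomials $\Phi_j$ at $\la$. We call the reduction \emph{admissible} if one of the following holds. Except in (A3), we require that $K=\bR[z]/(z^k)$ for a suitable homogeneous $z$, where $z=0$ if $k=1$.
\begin{itemize}
\item[(A1)] $J=\{i\}$, $\gamma=\al_i$, and either
\begin{itemize}
\item[(a)] $\Phi_i=u^{\la_i}+z$, or
\item[(b)] (a) fails, and $k=\la_i=2$ or the quadratic part of $\Phi_i\in\bR[u,z]$ is a product of two independent linear forms.
\end{itemize}
\item[(A2)] $J=\{i\}$, $\gamma=2\al_i$, $\Phi_i=u^4+z$ and $\chr\bR\ne2$.
\item[(A3)] $J=\{i\}$, $\gamma=\al_i$, $\la_i=2$, and $K$ is a Brauer tree algebra with two edges. Its vertices can be numbered so that $\dim e_1Ke_1\le\dim e_2Ke_2$ and $\Phi_i(0)e_2$ generates $\Rad(e_2Ke_2)$.
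\item[(A4)] $J=\{1,\dots,n\}$ is a path with $n\ge2$ and arbitrary edges, $\gamma=\al_1+\dots+\al_n$, $\la_1,\la_n\ge1$, and $\la_s=0$ for $1<s<n$. The elements
\[
q_0=\Phi_1(x_1),\qquad q_s=Q_{s,s+1}(x_s,x_{s+1})\ \ (0<s<n),\qquad q_n=\Phi_n(x_n)
\]
generate the ideal $(z,x_1,\dots,x_n)$ of $K[x_1,\dots,x_n]$. Here we put $c_{10}=\la_1$, $c_{n,n+1}=\la_n$ and
\[
m_s=k\prod_{0\le t<s}c_{t+1,t}\prod_{s<t\le n}c_{t,t+1}\qquad(0\le s\le n).
\]
\item[(A5)] $k=1$, $J=\{1,2\}$, $c_{12}=1$, $c_{21}\ge2$, $(\la_1,\la_2)=(1,2)$ and $\gamma=\al_1+\al_2$.
\item[(A6)] $k=1$, $J$ is of type $D_n$ $(n\ge4)$, $E_6$, $E_7$ or $E_8$, $\mu|_J=0$, and $\gamma$ is the highest root.
\item[(A7)] $k=1$, $J$ is of type $B_n$ $(n\ge2)$, $\mu|_J=0$, and $\gamma$ is the highest root.
\item[(A8)] $k=1$, $J$ is of type $B_n^{(1)}$ $(n\ge2)$ with short simple root $\al_n$, $\la|_J=\varpi_n$ and $\gamma=\delta$. Here $B_2^{(1)}=C_2^{(1)}$.
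\item[(A9)] $k=1$, $J$ is of type $D_{n+1}^{(2)}$ $(n\ge1)$, $\la|_J=\varpi_0$ and $\gamma=2\delta$. Here $D_2^{(2)}=A_1^{(1)}$.
\item[(A10)] $J$ is of type $B_n$ $(n\ge2)$, $\mu|_J=0$, $\gamma=2\epsilon_1$, $\Phi_1=u^2+z$ and $\chr\bR\ne2$.
\end{itemize}
\end{defn}

\subsection{Two algebras of type $B_2$}
For indecomposable projective modules $P_i,P_j$ we write $B_i=\End P_i$ and $H_{ij}=\Hom(P_i,P_j)$. If $P_i\oplus P_j$ satisfies condition (H) of the appendix, we also use the notation $u$, $\bar B_i$, $C$, $\bar C$ from there, and $u_{ij}\in B_i$ denotes the component of $u$. Thin pairs satisfy (H), with $u=Q$.

\begin{lemma}\label{B2}
Let $J=\{s,n\}$ with $c_{sn}=1$ and $c_{ns}=2$. Let $\la$ be the $J$-summit of $\mu$, with $A_\la=\bR[z]/(z^k)$ and indecomposable projective module $P$.
\begin{itemize}
\item[(L)] Suppose $(\la_s,\la_n)=(0,2)$, $\Phi_n=u^2+z$ and $\la-\mu=\al_s+2\al_n$. Put $P_n=F_nF_sF_nP$ and $P_s=F_sF_n^{(2)}P$. Then $B_n=\bR[y,x]/(y^{2k},(x+y)^2)$, and the annihilator of $H_{ns}$ in $B_n$ is $(x+y)$.
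\item[(G)] Suppose $(\la_s,\la_n)=(2,0)$, $\Phi_s=u^2+z$, $\la-\mu=2\al_s+2\al_n$ and $\chr\bR\ne2$. Put $P_s=F_sF_n^{(2)}F_sP$ and $P_n=F_n^{(2)}F_s^{(2)}P$. Then $P_s\oplus P_n$ satisfies {\rm(H)} with $\bar C=\bR$, and its endomorphism algebra is the Brauer line $(2k,2k,4k)$. The algebra $A_{\mu+\al_s}$ is $A_\la[y]/(y^2+z)$, with $\deg y=2d_s$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $Q=x_n^2-x_s$, and let $y$ be the first dot. It generates $U=\bR[y]/(y^{2k})$, and $z=-y^2$.

(L) We have $A_{\mu+\al_n}=U$. By \eqref{rec}, $\Phi_n$ at this weight is $(u^2-y^2)^2/(u-y)^2=(u+y)^2$, which gives $B_n$. The sum of the two dots of colour $n$ is central in $R(A_\la,\la-\mu)$. It acts as $x+y$ on $P_n$ and as $0$ on $P_s$, so $x+y$ kills $H_{ns}$. By adjunction $H_{ns}$ is a nonzero free $U$-module, so the annihilator is no larger.

(G) We have $A_{\mu+\al_s}=U$, the two dots of colour $n$ being the roots of $u^2-y$. By \eqref{rec},
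\[
B_s=U[y']/(y'^2-y^2),\qquad B_n=A_\la\langle2\rangle\ \text{ for the polynomial }u^4+z .
\]
These have dimensions $4k$ and $6k$, and each has two generators. Since $E_n^{(2)}P_s\simeq F_s^2P$, we have $\dim H_{sn}=\dim H_{ns}=2k$. By adjunction both are free of rank one over $U$.

The sum of the squares of the dots of colour $n$ acts on $P_s$ as $2y$. The sum of the dots of colour $s$ acts as $y+y'$ on $P_s$ and as $0$ on $P_n$. So (H) holds, $C=B_s/(y+y')$, and $u_{sn}$ generates $\Ann(y+y')=(y-y')$. Hence $\bar C=\bR$. As $\dim C\ge2$, the components of $u$ do not lie in $\Rad^2B_s$ or $\Rad^2B_n$. So $\bar B_s$ and $\bar B_n$ are uniserial, and Lemma \ref{two}(1) applies.
\end{proof}

\subsection{Their representation types}

\begin{prop}\label{suff}
Suppose that $\mu$ has an admissible reduction. Then $R_\mu$ is of finite type in {\rm(A1a)}, in {\rm(A6)}, and in {\rm(A4)} when at most one $m_s$ exceeds $1$. It is tame in all other cases.
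\end{prop}
\begin{proof}
Case (A1) is Lemma \ref{local}(2).

In (A2), the relations \eqref{grass} are $\eta_3=0$ and $z=-\eta_4$. So $A_\mu=\bR[s_1,s_2]/(\eta_3,\eta_4^k)$ with $\eta_3=s_1^3-2s_1s_2$. This algebra is tame by (R3).

In (A3), $A_\mu=K[x]/(\Phi_i)$ satisfies (H), and $\bar C$ maps onto $\bR[x]/(x^2)$. The cycle $u$ generates $\Rad(e_1Ke_1)$, so $\dim\bar B_1=2$. The algebra $B_2$ is uniserial by Lemma \ref{local}(1). So $A_\mu$ is tame by Lemma \ref{two}(2). The same lemma applies in (A5), where \eqref{thin} gives $\bar B_1=\bar C=\bR[x_2]/(x_2^2)$ and $B_2=\bR[x_2]/(x_2^{2+c_{21}})$.

In (A4), the indecomposable projective modules are
\[
P_s=F_s\,(F_{s+1}\cdots F_n)(F_{s-1}\cdots F_1)P\qquad(1\le s\le n),
\]
where $P$ is the indecomposable projective module at $\la$. For $|s-t|\ge2$ we have $\mu+\al_s+\al_t\notin\Omega$, so $H_{st}=0$. Each $\{s,s+1\}$ is a thin pair over $A_{\mu+\al_s+\al_{s+1}}$. With $D=K[x_1,\dots,x_n]$, formulas \eqref{rec} and \eqref{thin} give
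\begin{equation}\label{path}
B_s=D/(q_{s-1}q_s,\ q_t\ (t\ne s-1,s)),\qquad H_{s,s+1}\simeq D/(q_t\ (t\ne s)),\qquad \bar C=D/(q_0,\dots,q_n).
\end{equation}
The algebra $D/(q_t\ (t\ne s))$ has dimension $m_s$ for $0\le s\le n$, and by hypothesis it is generated by $q_s$. By Lemma \ref{glue}, $A_\mu$ is the Brauer line $(m_0,\dots,m_n)$. Now use (R1).

In (A6) and (A8), simple reflections show that $\mu+\al_j$ for $j\in J$, and $\mu+\al_j+\al_l$ for adjacent $j,l\in J$, are conjugate to $\la$. The elements $\mu+2\al_j$, and $\mu+\al_j+\al_l$ for nonadjacent $j,l$, have larger norm than $\la$, so they are not weights \cite[Prop.~11.4]{Kac}. Hence $B_j=\bR[x]/(x^{\mu_j+2})$, and $\dim H_{jl}$ is $1$ for adjacent and $0$ for nonadjacent vertices. Thus $A_\mu/\Soc A_\mu$ has radical square zero. Its separated quiver consists of two copies of $J$ in (A6), and is of type $\widetilde D_{2n+1}$ in (A8). Now use (R2).

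Case (A9) is $R^{\Lambda_0}(2\delta)$. It is tame by \cite{AIP} for $n=1$ and by \cite{AP2} for $n\ge2$.

The algebra (A7) is a truncation of (A9), by Lemma \ref{levi} for the subdiagram $\{1,\dots,n\}$ and the extremal weight $\varpi_0-2\al_0-\al_1$. By Lemma \ref{B2}(L) it has the truncation $\bR[x,y]/(x^2,y^2)$. So it is tame.

In (A10), the weights of $U(\g_J)V_\la$ other than $\mu$ are $\mu\pm2\epsilon_a$, $\mu\pm\epsilon_a\pm\epsilon_b$ and $\mu\pm\epsilon_a$, with multiplicity one, and $\mu$ has multiplicity $n$. By \eqref{rec} the algebra at $\mu+2\epsilon_s$ is $K$, with $\Phi_s=u^2+z$ for $s<n$. So Lemma \ref{B2}(G) applies to $\{n-1,n\}$. For $s<n-1$, the pair $\{s,s+1\}$ is thin over $\bR[y]/(y^{2k})$, with $\dim H_{s,s+1}=2k$, $\dim B_s=4k$ and $\bar B_s$ uniserial. Again $H_{st}=0$ for $|s-t|\ge2$. By Lemma \ref{glue}, $A_\mu$ is the Brauer line $(2k,\dots,2k,4k)$, which is tame.
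\end{proof}

The algebras (A6) are the zigzag algebras of Huerfano and Khovanov \cite{HK}. The algebra (A5) with $c_{21}=2$, and the cases $n=2$ of (A7), (A8) and (A10) with $k=1$, occur in type $C^{(1)}_\ell$ \cite{AP3,CH,AHSW}.

\section{Representations along a root string}

In this section and the next, $\mu\ne\Lambda$ is dominant and $R_\mu$ \emph{is not wild}.

\begin{prop}\label{kinds}
Let $i\in S$, and let $\la=\mu+p\al_i$ be the top of the $i$-string. Then $(\{i\},\la)$ satisfies the conditions of {\rm(A1)}, {\rm(A2)} or {\rm(A3)}, although it need not be a reduction.
\end{prop}

We say accordingly that $i$ is of the \emph{first}, \emph{second} or \emph{third kind}.

\begin{proof}
Put $K=A_\la$, $n=\la_i=2p+\mu_i$ and $\Phi_i=u^n+t_1u^{n-1}+\dots+t_n$. The algebra $T=K\langle p\rangle$ is not wild, and $K$ is indecomposable by Theorem \ref{block}. Every arrow between distinct vertices of the quiver of $K$ gives an arrow for $T$, because $T/(s_1,\dots,s_p)$ is a quotient of $K$ by central radical elements.

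\emph{Suppose $p\ge2$.} The quotient $H^*(\mathrm{Gr}(p,n))$ has $\emb=p$, so $p=2$. For $n\ge5$ its relations $\eta_{n-1},\eta_n$ lie in $(s_2^2)+\m^3$, so $n=4$. There are two loops at each vertex of $T$, so $K$ is local. Since $\emb T=2$, the relations \eqref{grass} show that $t_3$ and $t_4$ generate $K$. By degrees $t_1=t_2=0$, and then
\[
t_3=-\eta_3=-s_1(s_1^2-2s_2),\qquad t_4=s_2(s_1^2-s_2).
\]
If $t_3\ne0$, the homogeneous relations of $K$ lie in $(t_4)+(t_3,t_4)^2$. So those of $T$ lie in $(s_2^2)+\m^3$, which is impossible. Thus $t_3=0$, $K=\bR[z]/(z^k)$ with $z=t_4$, and $T=\bR[s_1,s_2]/(\eta_3,t_4^k)$. In characteristic $2$ these relations again lie in $(s_2^2)+\m^3$. So we have (A2).

\emph{Suppose $p=1$.} If $K$ is local, Lemma \ref{local} gives (A1). Let $K$ be nonlocal. Then $x$ gives a loop at every vertex of $T$. By (Q2) and (R2), $K$ has just two vertices, joined by one arrow in each direction, and $T$ has no other loop. So $K$ is generated by its idempotents, these arrows and $t_n$. Both $K$ and $T$ therefore satisfy (H), and $\bar C\ne\bR$ for $T$.

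By Lemma \ref{two}(2), we may number the vertices so that $e_2Te_2$ is uniserial and
\[
2=\dim\bar B_1=n\dim(e_1Ke_1/(u)).
\]
So $n=2$, $u$ generates $\Rad(e_1Ke_1)$, and $t_2$ generates $\Rad(e_2Ke_2)$. By Lemma \ref{two}(1), $K$ is a Brauer line $(1,m,r)$. As $e_2Ke_2$ is uniserial, $m=1$ or $r=1$. This is (A3).
\end{proof}

\begin{lemma}\label{second}
If $i$ is of the second kind, then $\mu+\al_i$ is uniserial.
\end{lemma}
\begin{proof}
We omit the index $i$ from $E_i$, $F_i$ and $\sigma_i$. Let $P$ be the indecomposable projective module at $\mu+2\al_i$. Then $\End(FP)=K[x]/(x^4+z)=\bR[x]/(x^{4k})$, so it suffices to show that $\dim V_{\mu+\al_i}=1$. Suppose not. By Theorem \ref{block} there is an irreducible $R_{\mu+\al_i}$-module $L$ with $EL=0$ whose projective cover $P_L$ satisfies
\[
Y=\Hom(FP,P_L)=\Hom(P,EP_L)\ne0 .
\]
The module $Y$ is free over $K=\bR[x^4]/(x^{4k})$. It is killed by $x^{4k-1}$, since the socle of a symmetric algebra kills the radical. If $k\ge2$, a Jordan block of size less than $4k$ is not free over $K$. Hence $k=1$.

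Let $L'$ be the top of $FL$ and $P'$ its projective cover, and put $P''=F^{(2)}P$. Then $B''=\End P''=H^*(\mathrm{Gr}(2,4))$ is generated by the first two power sums of the dots of colour $i$, which are central in $R_\mu$. By (Q4), $FP_L\simeq P'\oplus P''^{\oplus a}$ for some $a$. Since $E^2P_L=0$, we have $E^{(2)}FP_L\simeq(EP_L)^{\oplus3}$. Thus $H=\Hom(P'',P')$ satisfies
\[
\dim H+6a=3\dim Y .
\]
Also $\Hom(EP',L)\ne0$, so $P_L$ is a summand of $EP'$. Therefore $E^2P'\ne0$ and $H\ne0$.

Consider the truncation $\End(P''\oplus P')$. We have $EFL\simeq L\oplus L$, and $\sigma$ acts on $FL$ as the new dot, which is nonzero. So $FL$ gives a self-extension of $L'$ on which $\sigma\ne0$, and $\sigma$ is a loop at $P'$. By (R2) there is no other loop at $P'$ and no double arrow. Hence (H) holds, and $\dim H<\dim B''=6$ forces $\dim C=3$.

Now $B''$ is not uniserial and $\dim B''/(u)=3$, so Lemma \ref{two} leaves only $\bar C=\bR$. Then $B''\simeq\bR[u,v]/(uv,u^3-v^3)$, whose radical has fourth power zero. But $s_1^4\ne0$ in $B''$, because $\chr\bR\ne2$.
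\end{proof}

\begin{lemma}\label{third}
If $i$ is of the third kind, then $(\{i\},\mu+\al_i)$ is a reduction of $\mu$.
\end{lemma}
\begin{proof}
Put $\la=\mu+\al_i$. By (A3), the radicals of both local algebras of $A_\la$ lie in degrees at least $4d_i$. So
\begin{equation}\label{gap}
\text{$R_\la$ has no nonzero central element of degree $2d_j$ if $d_j<2d_i$.}
\end{equation}
Let $j$ be linked to $i$, and put $\rho=\la+\al_j$. If $\rho_j\ge1$, then $F_j$ is faithful on $R_\rho$-modules, so $\sigma_i=0$ in $R_\rho$. Lemma \ref{uni}(1) then gives $\rho+\al_i\notin\Omega$, and hence $\rho_i\ge1$. In view of Lemma \ref{descent}, we have $\rho_i=2-c_{ij}\ge1$ in all cases.

Suppose $c_{ij}=1$. Then $d_j\le d_i$, so $\la-\al_j\notin\Omega$ by \eqref{gap} and Lemma \ref{uni}(1). Hence
\[
2=\dim V_\la\le\dim V_\rho\le\dim V_{\mu+\al_j},
\]
and $j$ is of the third kind by Lemma \ref{second}. By symmetry $\rho_i=\rho_j=1$ and $\rho$ is $\{i,j\}$-maximal, so $A_\la=A_\rho$. By \eqref{rec}, $\Phi_i$ at $\la$ is a product of two linear factors whose constant terms are central of degree $2d_i$. Then $\Phi_i=u^2$ by \eqref{gap}, contrary to (A3).

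So $c_{ij}=0$. Then $\la\pm\al_j\in\Omega$, so $d_j\ge2d_i$. If $j$ were of the third kind, we would also have $d_i\ge2d_j$. Hence $\dim V_{\mu+\al_j}=1$, and every projective $R_{\mu+\al_j}$-module is a summand of $F_iM$ for a projective $R_\rho$-module $M$. Note that $F_jF_iM\simeq F_iF_jM$.

Let $P_1,P_2$ be the two indecomposable projective $R_\mu$-modules induced by $F_i$, and let $P'$ be an indecomposable projective module with $\Hom(P_1\oplus P_2,P')\ne0$. Then $E_iP'\ne0$. The module $P'$ is a summand of $F_jN$ for some $j\in S$ and some projective $N$. If $j\ne i$, then $E_iN\neq0$, so $j$ is linked to $i$. In either case $P'$ is $P_1$ or $P_2$. Theorem \ref{block} gives $\dim V_\mu=2$.
\end{proof}

\section{Representations when $\dim V_\mu\ge2$}

We now assume in addition that $\dim V_\mu\ge2$ and that no vertex is of the third kind. By Lemmas \ref{second} and \ref{uni}(3),
\begin{equation}\label{above}
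\text{every weight $\rho>\mu$ is uniserial.}
\end{equation}
For $j\in S$ put $U_j=A_{\mu+\al_j}$. The functor $F_j$ sends the indecomposable projective $U_j$-module to a multiple of one indecomposable projective module $P_j$. All indecomposable projective $R_\mu$-modules arise in this way. Choose $J\subseteq S$ so that the $P_j$ with $j\in J$ list them without repetition.

For distinct $i,j\in J$, adjunction shows that $H_{ij}\ne0$ if and only if $i$ and $j$ are linked. Linked vertices of $J$ are adjacent, since otherwise $F_iF_j\simeq F_jF_i$ would give $P_i\simeq P_j$. By Theorem \ref{block}, $J$ is connected under linking.

Let $J'\subseteq J$ be connected under linking. For linked $j,l\in J'$, the lines $V_{\mu+\al_j}$, $V_{\mu+\al_j+\al_l}$ and $V_{\mu+\al_l}$ lie in one irreducible $\g_{J'}$-submodule. By Lemma \ref{descent} and \eqref{above}, this submodule contains $V_\rho$ for all $\rho\neq\mu$ in $\mu+\rlQ^+_{J'}$. So $\mu$ has a $J'$-summit $\la(J')$, and the multiplicity of $\mu$ in the submodule is $|J'|$. In particular $(J,\la(J))$ is a reduction. Our aim is to prove that it is admissible.

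\subsection{Rank two}

\begin{lemma}\label{ranktwo}
Let $i,j\in J$ be linked and $\la=\la(\{i,j\})$. Then $(\{i,j\},\la)$ is a thin pair, or is as in Lemma \ref{B2}{\rm(L)} with $k=1$, or is as in Lemma \ref{B2}{\rm(G)}, or satisfies the conditions of {\rm(A9)} with $n=1$.
\end{lemma}
\begin{proof}
Write $(a',b')$ for $\la-a'\al_i-b'\al_j$, and put $\mu=(a,b)$, $K=A_\la$, $c=c_{ij}$ and $c'=c_{ji}$. Both $(a-1,b)$ and $(a,b-1)$ are weights. By \eqref{above}, a weight $(a',b')$ with $a'\le a$ and $b'\le b$ which is not uniserial equals $\mu$.

If $\la_i,\la_j\ge1$, then $(1,1)$ has multiplicity two, and we have a thin pair. So assume $\la_j=0$ and $m=\la_i\ge1$. Then $a\ge2$, because $(0,b)$ is not a weight.

\emph{Case 1: $m\ge2$ and $c\ge2$.} The weight $(1,0)$ is uniserial, so $\Phi_i=u^m+z$ and $A_{(1,0)}$ is generated by the first dot $y$. The algebra $A_{(1,1)}=A_{(1,0)}[w]/(Q_{ij}(y,w))$ is uniserial too, so $c'=1$. The weight $(1,1)$ is the top of its $i$-string, with $h_i$-value $m+c-2\ge2$. By Lemma \ref{local}(2), $(2,1)$ is not uniserial, so it is $\mu$, and $m+c-2=2$. Thus we are in Lemma \ref{B2}(L), where $B_n$ is wild unless $k=1$.

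\emph{Case 2: $m\ge2$ and $c=1$.} The weights $(a',1)$ have multiplicity one, and so do all weights if $c'=1$. Hence $b\ge2$ and $c'\ge2$. The weight $(2,0)$ is the top of its $j$-string, with $h_j$-value $2c'\ge4$. So $(2,2)$ is not uniserial and equals $\mu$, and $j$ is of the second kind. Therefore $c'=2$, $\chr\bR\ne2$, and $A_{(2,0)}$ has no nonzero element of degree $4d_j=2d_i$. Lemma \ref{uni}(1) gives $m=2$. As $(1,0)$ is uniserial, $\Phi_i=u^2+z$. This is Lemma \ref{B2}(G).

In the remaining cases $m=1$. Then $b\ge2$, because $(a,0)$ is not a weight. Write $\Phi_i=u-y$ with $y\in\Rad K$.

\emph{Case 3: $m=1$ and $c,c'\ge2$.} The algebra $A_{(1,1)}=K[w]/(Q_{ij}(y,w))$ is uniserial, so $K=\bR$ and $w\ne0$. The algebra $A_{(2,1)}$ is obtained from it by adjoining a root of a polynomial of degree $c-1$, so it contains $w$, which has degree $2d_j$. The weight $(2,1)$ is the top of its $j$-string, with $h_j$-value $2c'-2$. By Lemma \ref{local}(2), $\mu=(2,2)$ and $c'=2$. If $c\ge3$, uniseriality of $(2,1)$ requires $d_j=(c-1)d_i$, whereas $d_j=cd_i/2$. So $c=2$, and we have (A9) with $n=1$.

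\emph{Case 4: $m=1$ and $c'=1$.} Dominance gives $1+cb\ge2a\ge4b$, so $c\ge4$ and $a\ge4$. The weight $(1,1)$ is the top of its $i$-string, with $h_i$-value $c-1$, and $(3,1)$ is uniserial. So $c=4$, and $A_{(3,1)}$ is generated by a nonzero element of degree $2d_i$. The same holds at $(3,2)=r_j(3,1)$, which is the top of its $i$-string, with $h_i$-value $3$. By Lemma \ref{local}(2) the algebra at $(4,2)$ is wild. Then $\mu=(4,2)$, a contradiction.

\emph{Case 5: $m=1$, $c=1$ and $c'\ge2$.} Dominance gives $c'a\ge2b\ge4a-2$, so $c'\ge3$. As $(1,2)$ is uniserial, $c'=3$, and then $\mu=(2,3)$. Take $Q_{ij}=x_j^3-x_i$. We have $A_{(1,2)}=K[w]/(w^3-y)$, where the two dots $w_1,w_2$ of colour $j$ and $w$ are the three roots of $u^3-y$. By \eqref{rec}, $\Phi_i=u-y$ at $(1,2)$. At $(2,2)$, which is the top of its $j$-string,
\[
\Phi_j=(u^3-y)^2(u-w_1)^{-2}(u-w_2)^{-2}=(u-w)^2 .
\]
Here $w$ generates $A_{(2,2)}$ and $w^2\ne0$. So $B_j$ is wild by Lemma \ref{local}(2), a contradiction.
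\end{proof}

\subsection{The diagram $J$}

\begin{lemma}\label{tree}
\begin{enumerate}
\item The Dynkin diagram $J$ is a tree, so its adjacent vertices are linked.
\item If $J'\subseteq J$ is of affine type, then $\mu|_{J'}$ has positive level. If the level is one, then $J'=J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\la=\la(J)$. Add a vertex $\infty$ to the underlying simple graph of $J$, and join it to the $j$ with $\la_j>0$. For $J''\subseteq J$, the multiplicity of $\la-\sum_{j\in J''}\al_j$ is the number of acyclic orientations of $J''\cup\{\infty\}$ whose only source is $\infty$. Indeed, in a multiplicity-free degree the only Serre relations are commutations. This number is $0$ for a disconnected graph, $1$ for a tree, and at least $2$ otherwise.

Suppose that $J$ contains a cycle. By \eqref{above}, $\mu=\la-\sum_{j\in J}\al_j$, and deleting any $v\in J$ from $J\cup\{\infty\}$ leaves a tree. So the cycle passes through all of $J$, and for every $v$ exactly one vertex of $J\setminus\{v\}$ is joined to $\infty$. This is impossible, as $|J|\ge3$.

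(2) An irreducible integrable highest weight $\g_{J'}$-module of level at most zero is one-dimensional. So if $\rho,\rho+\al_s\in\Omega$ with $s\in J'$, then $\rho$ has positive level. Apply this to $\rho=\mu$, and to $\rho=\mu+\al_l$ for a vertex $l\in J\setminus J'$ adjacent to $J'$.
\end{proof}

In the next lemma we allow $D_3=A_3$ and $D_2=A_1\times A_1$. The symbol $\epsilon_1$ denotes the highest weight of the vector representation, so that $2\epsilon_1\in\rlQ^+_{J'}$.

\begin{lemma}\label{tail}
Let $J'\subset J$ be of type $B_n$ or $D_n$ with $n\ge2$ and $\mu|_{J'}=0$. Let $t\in J\setminus J'$ satisfy $\al_t|_{J'}=-\epsilon_1$, $\mu_t\ge1$, and $c_{ts}=\mu_t+1$ for its neighbours $s\in J'$. Then $\mu_t=1$, and $J=J'\cup\{t\}$ is of type $D^{(2)}_{n+1}$ or $B_n^{(1)}$ respectively. The weight $\rho=\mu+2\al_t+2\epsilon_1$ is conjugate to $\mu+\al_t$, and $\rho|_J=\varpi_t$.
\end{lemma}
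\begin{proof}
The weight $\mu+\al_t$ is conjugate to $\mu+\al_t+2\epsilon_1$, whose $h_t$-value is $-\mu_t$. So $\rho\in\Omega$. It vanishes on $J'$, and $\rho_t=2-\mu_t$. Lemma \ref{descent} forces $\mu_t=1$, and then $\rho=r_t(\rho-\al_t)$. The diagram $J'\cup\{t\}$ is affine of the stated type and $\mu$ has level one on it, so it equals $J$.
\end{proof}

\subsection{Classification}
For a thin edge $\{i,j\}$ of $J$, put $m_{ij}=\mu_i+2-c_{ij}\ge1$. By \eqref{thin},
\begin{equation}\label{dims}
\dim B_i=(\mu_i+2)\dim U_i,\qquad \dim H_{ij}=m_{ij}\dim U_i,\qquad \dim U_i=m_{ji}\dim A_{\mu+\al_i+\al_j}.
\end{equation}
If $j$ and $l$ are distinct neighbours of $i$, then $H_{jl}=0$ by Lemma \ref{tree}(1). Hence
\begin{equation}\label{kill}
\text{the endomorphisms of $P_i$ which factor through $P_l$ annihilate $H_{ij}$.}
\end{equation}

\begin{prop}\label{nec}
The reduction $(J,\la(J))$ is admissible.
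\end{prop}
\begin{proof}
If an edge is of the last type in Lemma \ref{ranktwo}, it is all of $J$ by Lemma \ref{tree}(2), and we have (A9). Assume that there is no such edge.

\emph{Step 1: a thin edge $\{i,j\}$ with $\bar C\ne\bR$.} Suppose that $i$ has another neighbour $l$. By \eqref{kill}, the quiver of $\End(P_j\oplus P_i\oplus P_l)$ has loops at $i$ and $j$, and arrows in both directions along both edges. This is wild. So $J=\{i,j\}$; put $\la=\la(J)$.

By Lemma \ref{two}(2) we may assume that $\dim\bar B_i=2$ and that $B_j=U_j[x_j]/(\Phi_jQ)$ is uniserial. The constant term of $\Phi_jQ$ lies in $\Rad^2U_j$, so $U_j=\bR$ by Lemma \ref{local}(1). Hence $A_\la=\bR$ and $\la_i=1$. Now $\dim\bar B_i=c_{ij}\la_j$ and $\bar C=\bR[x]/(x^{\la_j},x^{c_{ji}})$. So $\la_j=2$, $c_{ij}=1$ and $c_{ji}\ge2$, which is (A5).

From now on every thin edge has $\bar C=\bR$, so Lemma \ref{two}(1) describes it.

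\emph{Step 2: an edge of type {\rm(L)} or {\rm(G)}.} Let $J'=\{1,\dots,n\}$ be a maximal subdiagram of type $B$ which contains this edge $\{n-1,n\}$ and on which $\mu$ vanishes. The weights $\mu+\al_s$ with $s<n$ are conjugate under $r_1,\dots,r_{n-1}$. So $U_s\simeq U_{n-1}$, which is $\bR$ in type (L), and is generated by a nonzero element of degree $2d_s$ in type (G).

Suppose that $l\in J\setminus J'$ is adjacent to $s\in J'$. The edge $\{s,l\}$ is thin. Otherwise two double edges and the path between them would form an affine diagram on which $\mu$ vanishes, contrary to Lemma \ref{tree}(2). Since $m_{sl}\ge1$, we get $c_{sl}=m_{sl}=1$.

We claim that $s\ne n$. In type (G) we have $\mu+2\al_n\in\Omega$, so $n$ lies on no thin edge. In type (L), \eqref{kill} and Lemma \ref{B2} would give $u_{nl}\in(x+y)$, so $u_{nl}^2=0$. But $\dim H_{nl}=2$ and $\bar C=\bR$ give $u_{nl}^2\ne0$.

Next we claim that $m_{ls}=1$. In type (L) this follows from \eqref{dims}. In type (G), $\sigma_l$ acts on $U_{n-1}$ through the algebra at $\la(\{n-1,n\})$, so it lies in $\Rad^2U_{n-1}$. By Lemma \ref{uni}(2) it lies in $\Rad^2U_s$. If $m_{ls}\ge2$, then $\mu+\al_s\pm\al_l\in\Omega$, contrary to Lemma \ref{uni}(1).

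Thus $c_{ls}=\mu_l+1$ and $U_l\simeq U_s$. If $\mu_l=0$, then $l$ either enlarges $J'$ or creates a subdiagram of type $B^{(1)}$ on which $\mu$ vanishes. Both are impossible. So Lemma \ref{tail} applies to $\{s,\dots,n\}$ and $t=l$. It shows that $J$ is of type $D^{(2)}$, and that $\rho=\mu+2\delta$ has $A_\rho\simeq U_s$.

In type (L), $\rho$ is $J$-maximal by Lemma \ref{uni}(1), and we have (A9). In type (G), $\rho-2\al_l$ is conjugate to $\mu+2\al_n$ and has $h_l$-value $-3$. So $\rho\pm\al_l\in\Omega$, and $A_\rho$ has a nonzero element of degree $2d_l=d_s$. This contradicts the description of $U_s$.

It remains to consider $J=J'$. In type (L), $\mu+\epsilon_1+\epsilon_2$ is conjugate to $\mu+\al_{n-1}$. So its algebra is $\bR$, it is $J$-maximal, and we have (A7). In type (G), $\mu+2\epsilon_1$ is a weight. If $\la(J)$ were higher, then $\mu+2\epsilon_1+\epsilon_2$ would be a weight, and so would its conjugate $\mu+\al_{n-1}+3\al_n$. This contradicts $\la(\{n-1,n\})=\mu+2\al_{n-1}+2\al_n$. So $\la(J)=\mu+2\epsilon_1$. As $\la(J)-\al_1$ is uniserial, $\Phi_1=u^2+z$, and we have (A10).

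\emph{Step 3: all edges are thin.} Call an edge \emph{light} if $\dim H_{ij}=1$. Let $j,l$ be distinct neighbours of $s$, and suppose that $\{s,j\}$ is not light. By \eqref{kill}, $(u_{sl})\subseteq\Ann H_{sj}=(v)$.

We claim that equality holds. This is clear if $\dim(v)=1$. Otherwise $B_s$ is not uniserial, whereas $B_s/(u_{sl})$ is, so $u_{sl}\notin\Rad^2B_s$ and the claim follows. By \eqref{dims}, equality means that $m_{sj}+m_{sl}=\mu_s+2$. If $s$ has a third neighbour $l'$, then $(u_{sl})=(u_{sl'})=(v)$ and $v^2=0$. This forces $\dim(v)=1$, so the edges $\{s,l\}$ and $\{s,l'\}$ are light and $\mu_s\ge1$. Therefore one of the following holds.
\begin{itemize}
\item[(i)] $J=\{1,\dots,n\}$ is a path, and $m_{s,s-1}+m_{s,s+1}=\mu_s+2$ for $1<s<n$.
\item[(ii)] Some vertex $s$ meets three light edges, or meets two light edges and has $\mu_s\ge1$.
\end{itemize}

In case (i) put $\theta=\mu+\al_1+\dots+\al_n$. Then $\theta_1,\theta_n\ge1$, and $\theta_s=0$ for $1<s<n$. We show by induction on $n$ that $\la(J)=\theta$, the case $n=2$ being the definition of a thin edge. For $n\ge3$, the induction hypothesis and Lemma \ref{descent}(2) give $\theta\in\Omega$. Suppose $\theta+\al_s\in\Omega$.

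If $1<s<n$, then $\theta-\al_s\in\Omega$. We may subtract $\al_{s-1},\dots,\al_2$ and $\al_{s+1},\dots,\al_{n-1}$ in turn, each from a weight with positive value on the corresponding coroot. Then $1$ and $n$ are linked, which is false. If $s=1$, subtracting $\al_n,\dots,\al_3$ in the same way gives $\mu+2\al_1+\al_2\in\Omega$, which is false because $\{1,2\}$ is thin. The case $s=n$ is symmetric.

So $\la(J)=\theta$. The formulas \eqref{path} hold without the generating condition of (A4), and they show that this condition is $\bar C=\bR$. Thus we have (A4).

In case (ii) let $\Delta$ be the component of $s$ in the graph of light edges. For $j\in\Delta$, \eqref{dims} gives $U_j=\bR$, $B_j=\bR[x]/(x^{\mu_j+2})$, and $c_{jl}=\mu_j+1$ for its neighbours $l\in\Delta$. The quiver of the truncation to $\Delta$ is the double of $\Delta$, with a loop at each $j$ such that $\mu_j\ge1$. Its separated quiver consists of two copies of $\Delta$, joined by one edge for each loop. Both copies of $s$ have valency at least three.

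If there is no loop, then $\Delta$ is simply laced and $\mu|_\Delta=0$. By (R2) and Lemma \ref{tree}(2), it is of type $D$ or $E$. Every edge at a vertex $j\in\Delta$ is light, since $\dim B_j=2$, so $\Delta=J$. The sum of $\mu$ and the highest root is conjugate to $\mu+\al_j$, so it is $J$-maximal by Lemma \ref{uni}(1). This is (A6).

If there is a loop, (R2) shows that there is exactly one, at a vertex $t$ say, and that the separated quiver is of type $\widetilde D$. So Lemma \ref{tail} applies to $\Delta\setminus\{t\}$, which is of type $D_n$ with $n\ge2$. The weight $\rho=\mu+\delta$ has $A_\rho=\bR$, so it is $J$-maximal. This is (A8).
\end{proof}

\section{Representation type}

\subsection{Representation type of $R^\Lambda(\beta)$}
Recall that $R^\Lambda(\beta)\ne0$ if and only if $\Lambda-\beta\in\Omega$.

\begin{thm}\label{main}
Let the symmetrizable Cartan matrix, the polynomials $Q_{ij}$, the dominant integral weight $\Lambda$ and the algebraically closed field $\bR$ be arbitrary. Let $\Lambda-\beta\in\Omega$, and let $\mu$ be the dominant weight in its Weyl group orbit. Then $R^\Lambda(\beta)$ is
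\begin{enumerate}
\item simple if $\mu=\Lambda$;
\item of finite representation type but not semisimple if $\mu$ has a reduction of type {\rm(A1a)} or {\rm(A6)}, or of type {\rm(A4)} with at most one $m_s>1$;
\item of tame representation type if $\mu$ has any other admissible reduction;
\item of wild representation type otherwise.
\end{enumerate}
Moreover, if $R^\Lambda(\beta)$ is not wild and $\dim V_\mu\ne2$, then every weight $\rho>\mu$ is uniserial.
\end{thm}
\begin{proof}
By (Q3) we may replace $R^\Lambda(\beta)$ by $R_\mu$. Part (1) is clear, and (2) and (3) are Proposition \ref{suff}. Suppose that $\mu\ne\Lambda$ and $R_\mu$ is not wild. If some vertex is of the third kind, Lemma \ref{third} gives a reduction of type (A3), and $\dim V_\mu=2$. Otherwise all weights above $\mu$ are uniserial, by Lemmas \ref{second} and \ref{uni}(3). In that case Proposition \ref{kinds} gives a reduction of type (A1) or (A2) if $\dim V_\mu=1$, and Proposition \ref{nec} gives an admissible reduction if $\dim V_\mu\ge2$.
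\end{proof}

\begin{Rmk}
Only finitely many pairs $(J,\la)$ have to be examined, and $J\subseteq S$. When $\dim V_\la=1$, the algebra $K$ and the polynomials $\Phi_j$ are found from \eqref{rec} and \eqref{grass} by going down from $\Lambda$.

For example, take type $A^{(1)}_\ell$ with $\ell\ge2$, $Q_{s,s+1}=u+v$ for $s<\ell$, $Q_{\ell0}=u+tv$, $\Lambda=k\varpi_0$ with $k\ge2$, and $\beta=\delta$. For $J=\{1,\dots,\ell\}$ and $\la=\Lambda-\al_0$ we find $K=\bR[z]/(z^k)$. The elements in (A4) are $x_1+z$, the $x_s+x_{s+1}$, and $x_\ell+tz$. They generate exactly when $t\ne(-1)^{\ell+1}$, which is the condition for tameness in \cite{ASW}.

For an example of (A3), take type $B_3$ with $\Lambda=\varpi_1+\varpi_2$, $\mu=\varpi_2$ and $J=\{3\}$. Here $K$ is the Brauer line $(1,1,1)$ and $\Phi_3=u^2-\sigma_2$.
\end{Rmk}

\subsection{The algebras $R^{\Lambda_0}(k\delta)$}

\begin{cor}\label{levelone}
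Let $\g$ be affine, $\Lambda_0=\varpi_0$ and $k\ge1$. The algebra $R^{\Lambda_0}(k\delta)$ is
\begin{enumerate}
\item of finite type if $k=1$ and $\g$ is twisted or of type $A^{(1)}_\ell$, $D^{(1)}_\ell$ or $E^{(1)}_\ell$;
\item tame if $k=1$ and $\g$ is of type $B_\ell^{(1)}$ or $C_2^{(1)}$, or if $k=2$ and $\g$ is of type $A_1^{(1)}$, $D^{(2)}_{\ell+1}$ or $D_4^{(3)}$;
\item wild otherwise.
\end{enumerate}
\end{cor}
\begin{proof}
Type $A^{(2)}_{2\ell}$ is treated in \cite{AP1}, so we exclude it. Put $\mu=\Lambda_0-k\delta$.

Let $k=1$. Then $(I\setminus\{0\},\Lambda_0-\al_0)$ is a reduction with $K=\bR$. Its module is the adjoint module if $\g$ is untwisted, and has the highest short root as highest weight if $\g$ is twisted. In the twisted types and in type $A^{(1)}_\ell$, the set $S$ is a simply laced path. It gives a reduction of type (A1a), or of type (A4) with all $m_s=1$. Types $D^{(1)}_\ell$ and $E^{(1)}_\ell$ give (A6), and types $B^{(1)}_\ell$ and $C_2^{(1)}$ give (A7). In the other untwisted types, the weights above $\mu$ have multiplicity one and $\dim V_\mu=|S|=\ell$. So an admissible reduction would have $J=S=I\setminus\{0\}$, and this reduction is not in the list.

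Let $k\ge2$. The negative part of the homogeneous Heisenberg subalgebra acts freely on the highest weight vector. Hence, if $k\ge3$ or the root $\delta$ has multiplicity at least two, then $\dim V_\mu\ge3$ and $\dim V_{\mu+\delta}\ge2$. The algebra is then wild by the last assertion of Theorem \ref{main}. There remain $k=2$ in types $A_1^{(1)}$ and $D^{(2)}_{\ell+1}$, which is (A9), and $k=2$ in type $D_4^{(3)}$. In the last case $\dim V_\mu=2$ \cite[Prop.~12.13]{Kac}. The weight $\mu+\al_0+\al_1=r_2r_1r_2r_1r_0\Lambda_0$ and $J=\{0,1\}$ give a reduction of type (A4) with multiplicities $(1,2,2)$.
\end{proof}

\section{Appendix}

\subsection{Symmetric algebras with two vertices}
Let $E$ be a basic symmetric algebra with two primitive idempotents $e_1,e_2$ and centre $Z$. We consider the following condition.
\begin{itemize}
\item[(H)] $E$ is generated by $e_1$, $e_2$, $Z$, and nonzero elements $\al\in e_1Ee_2$ and $\beta\in e_2Ee_1$.
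\end{itemize}
Under (H) the element $u=\al\beta+\beta\al$ is central, and
\[
B_s=e_sEe_s=Ze_s,\qquad e_1Ee_2=Z\al,\qquad e_2Ee_1=Z\beta .
\]
The symmetrizing form pairs the last two spaces perfectly. So $\al$, $\beta$, $ue_1$ and $ue_2$ have the same annihilator in $Z$. Put
\[
C=Z/\Ann\al,\qquad \bar B_s=B_s/uB_s,\qquad \bar C=C/uC .
\]
Then $uB_s\simeq C$, and $\bar C$ is a quotient of both $\bar B_1$ and $\bar B_2$.

\begin{lemma}\label{two}
Assume {\rm(H)}. If $E$ is not wild, then $\bar B_1$ and $\bar B_2$ are uniserial. Suppose that they are.
\begin{enumerate}
\item If $\bar C=\bR$, then $\Ann_{B_s}(u)$ is a principal ideal $(v_s)$ and $\Rad B_s=(u,v_s)$. The algebra $E$ is the Brauer line $(\dim\bar B_1,\dim C,\dim\bar B_2)$.
\item Let $\bar C\ne\bR$. If $E$ is not wild, the vertices can be numbered so that $\dim\bar B_1=2$ and $B_2$ is uniserial. Conversely, this condition implies that $E$ is tame, provided that $E$ is graded with $\al,\beta$ homogeneous and $\Rad B_1,\Rad B_2$ in positive degrees.
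\end{enumerate}
\end{lemma}
\begin{proof}
The quiver of $E$ has $\emb\bar B_s$ loops at $s$, so the first assertion follows from (R2).

(1) The ideal $\Ann_{B_s}(u)=(uB_s)^\perp$ is dual to $\bar B_s$, and hence isomorphic to $\bar B_s$. So it has a generator $v_s$, and $B_s/(u,v_s)=\bar C=\bR$. The element $v_s$ kills $\al$ and $\beta$. The powers $u^{\dim C}e_s$ and $v_s^{\dim\bar B_s}$ both span $\Soc B_s$, and they are equal after rescaling $v_s$. These are the relations of the Brauer line.

(2) Choose $y\in\Rad Z$ which generates $\bar C$. It generates both $\bar B_s$. So $E$ is generated by its idempotents, $\al$, $\beta$ and the loops $y_s=ye_s$, which satisfy
\begin{equation}\label{comm}
y_1\al=\al y_2,\qquad y_2\beta=\beta y_1 .
\end{equation}
In particular $E$ is not of finite type, by (R2).

For $X_1,X_2\subseteq\{y^2,u\}$, let $\Theta(X_1,X_2)$ be the algebra on this quiver defined as follows. We impose \eqref{comm}, and we kill all paths of length three and those of the cycles $y^2e_s,ue_s$ which are not named in $X_s$. Then $E$ maps onto $\Theta(X_1,X_2)$, provided that $y^2\in X_s$ only if $\dim\bar B_s\ge3$, and $u\in X_s$ only if $B_s$ is not uniserial. Indeed, after imposing these relations on $E$, the spaces $e_1Ee_2$ and $e_2Ee_1$ become $\bar C/(y^2)$, which has dimension two. The two provisos say that $e_s$, $y_s$ and the named cycles remain independent in $B_s$.

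The algebra $\Theta(X_1,X_2)$ has a Galois covering with torsion-free group and object set $\mathbb Z^2$. The point $(a,b)$ lies over $1$ or $2$ according as $a$ is even or odd. From a point over $s$ there are nonzero morphisms, unique up to scalars, to its translates by $(1,0)$, $(0,1)$ and $(1,1)$. There is also one to the translate by $(0,2)$ if $y^2\in X_s$, and one to the translate by $(2,0)$ if $u\in X_s$. By \cite{DS}, $\Theta(X_1,X_2)$ is wild if the covering has a wild finite full subcategory.

If $X_1=X_2=\{y^2\}$, the points
\[
(0,1);\qquad(0,0);\qquad(1,1),\,(1,-1),\,(2,-1);\qquad(0,2),\,(-1,2),\,(-1,3),\,(-2,3)
\]
span the path category of a star with arms of lengths $1,3,4$, which is wild. Exchanging the coordinates settles $X_1=X_2=\{u\}$. If $X_1=\{y^2,u\}$ and $X_2=\emptyset$, the points
\[
(0,0),\,(2,-2),\,(4,-4);\qquad(0,2),\,(1,1),\,(2,0),\,(3,-1),\,(4,-2)
\]
span the path category of a tree which properly contains $\widetilde D_6$.

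So if $E$ is not wild, then at most one $\bar B_s$ has dimension at least three, at most one $B_s$ is not uniserial, and these do not happen for the same $s$. This gives the stated condition.

Conversely, assume the condition and take $y$ homogeneous. After rescaling we have $\beta\al=y_2^r$ with $r\ge2$. Since $y_1^2\in uB_1$, the grading gives $y_1^2=a\al\beta$, where $a\in\bR$ and $a=0$ unless $r=2$.

If $a=0$, consider the algebras defined by the vanishing of all paths of a fixed large length and by
\[
y_1^2=0,\qquad \al y_2=ty_1\al,\qquad y_2\beta=t\beta y_1,\qquad \beta\al=ty_2^r .
\]
For $t\ne0$ they are all isomorphic and have $E$ as a quotient. For $t=0$ the algebra is special biserial. By Crawley-Boevey's degeneration theorem \cite[Theorem B]{CB2}, $E$ is not wild.

If $a=1$, the element $b=y_1-\al+\beta-y_2$ has square zero, and $E$ is generated by $e_1$ and $b$. So $E$ is a quotient of the clannish algebra generated by an idempotent and an element of square zero, which is tame \cite{CB1}.

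If $a\ne0,1$, the relations \eqref{comm}, $\beta\al=y_2^2$ and $\al\beta=a^{-1}y_1^2$ define the symmetric algebra $A_2(a^{-1})$ of tubular type, which is tame \cite{BS}. The algebra $E$ is a quotient of it.
\end{proof}

\subsection{Brauer lines}

\begin{lemma}\label{glue}
Let $A$ be a basic symmetric algebra with primitive idempotents $e_1,\dots,e_n$, and put $B_s=e_sAe_s$. Suppose that $e_sAe_t=0$ for $|s-t|\ge2$, and that each pair $\{s,s+1\}$ satisfies {\rm(H)}. Suppose that there are integers $m_0,\dots,m_n$ with $\dim e_sAe_{s+1}=m_s$ and $\dim B_s=m_{s-1}+m_s$. If $\bar C=\bR$ for one pair, and $\bar B_1$ and $\bar B_n$ are uniserial, then $A$ is the Brauer line $(m_0,\dots,m_n)$.
\end{lemma}
\begin{proof}
For $1<s<n$ we have $u_{s,s-1}u_{s,s+1}=0$. By dimensions, each of these two elements generates the annihilator of the other. So both pairs containing $s$ have $\bar C=B_s/(u_{s,s-1},u_{s,s+1})$, and therefore $\bar C=\bR$ for all pairs. Thus these two elements generate $\Rad B_s$, and their powers with exponents $m_{s-1}$ and $m_s$ span $\Soc B_s$. At the two ends we have the elements $v_1$ and $v_n$ constructed in Lemma \ref{two}(1). Rescaling the generators from left to right gives the relations of the Brauer line.
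\end{proof}

\end{document}
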